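# Beating almost every tour and almost every assignment

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every constant $C$ we give a deterministic polynomial-time algorithm for the travelling salesman problem, with arbitrary and possibly asymmetric costs, whose tour is beaten by at most a fraction $n^{-C\log n}$ of all tours. The best previous bound was $1/2+o(1)$. Under the Exponential Time Hypothesis our bound is optimal. For the general quadratic assignment problem we show that the support of every $k$-wise uniform distribution on permutations contains a solution in the top $\varepsilon$-fraction, where $k$ depends only on $\varepsilon$. This raises the polynomial-time domination ratio of that problem from $\Omega(n^{-2})$ to $1-\varepsilon$.

## 1. Introduction

The quadratic assignment problem (QAP) asks to maximize
$$f(\sigma)=\sum_{i,j=1}^n c^{ij}_{\sigma(i)\sigma(j)}\tag{1}$$
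over the symmetric group $S_n$. The travelling salesman problem (TSP) is a special case.

Barvinok and Stephen [BS] studied the distribution of the values of $f$, in order to obtain guarantees for algorithms based on random or partial enumeration. They showed that, with constant probability, the best of $O(n^2)$ random permutations satisfies
$$f(\sigma)-\mathbb Ef\ \ge\ \Omega(n^{-2})\,(\max f-\mathbb Ef).$$
We will see that no polynomial-time algorithm improves the exponent $2$ unless P = NP. The question that remains is how high in the distribution of values an efficient algorithm can get.

Following Glover and Punnen [GP], an algorithm has *domination ratio* at least $r(n)$ if, on every instance of size $n$, its output is at least as good as a fraction $r(n)$ of all solutions. Algorithms are deterministic and their inputs are rational.

### Previous results

**TSP.** Glover and Punnen conjectured that ratio $1/\mathrm{poly}(n)$ is impossible in polynomial time unless P = NP. Gutin and Yeo [GY2] obtained $1/(n-1)$; results of this kind go back to Rublineckii and Sarvanov (see [KOP]). Alon, Gutin and Krivelevich [AGK] asked for a constant ratio. Kühn and Osthus [KO] obtained $1/2-o(1)$ by combining their Hamilton decomposition theorem with [GY1]. To my knowledge this is the best previous result for arbitrary costs.

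For symmetric costs in $\{0,1\}$, Kühn, Osthus and Patel [KOP] obtained $1-6n^{-1/28}$. They also showed that the Exponential Time Hypothesis (ETH) rules out $1-\exp(-(\log n)^C)$ for some constant $C$.

**QAP.** Gutin and Yeo [GY2] obtained ratio $1/(n(n-1))$ for prime powers $n$. Theorem 5.1 of [BS], applied to $-f$, gives ratio $\Omega(n^{-2})$ for all $n$ to any algorithm that matches the average. I know of no better bound.

### New results

**Theorem 1.** *Fix $0<\delta<1$. There is an algorithm that takes a symmetric or asymmetric TSP instance on $n$ cities and an integer $1\le k\le n^{1-\delta}$, and outputs a tour such that at most a fraction $n^{-k}$ of all tours are strictly cheaper. Its running time is $2^{O(k)}$ times a polynomial in the input length.*

*In particular, for every constant $C$, domination ratio $1-n^{-C\log n}$ is achievable in polynomial time.*

For comparison, taking the best of polynomially many random tours gives only $1-1/\mathrm{poly}(n)$.

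A distribution on $S_n$ is *$k$-wise uniform* if the images of any $k$ points have the same joint law as under the uniform distribution.

**Theorem 2.** *For every $\varepsilon>0$ there is a $k$ with the following property. For every $n$, every function $f$ of the form (1), and every $k$-wise uniform distribution $\mathcal D$ on $S_n$, a uniformly random $\sigma\in S_n$ satisfies*
$$\mathbb P\Big(f(\sigma)>\max_{\pi\in\operatorname{supp}\mathcal D}f(\pi)\Big)<\varepsilon .$$
*Consequently, for every fixed $\varepsilon>0$, the QAP has a polynomial-time algorithm with domination ratio $1-\varepsilon$. It evaluates $f$ on a list of permutations that depends only on $n$ and $\varepsilon$.*

This is a one-sided analogue, for the symmetric group, of the theorem of Diakonikolas, Kane and Nelson [DKN] on quadratic threshold functions on the Boolean cube.

**Theorem 3.**

*(a) Under ETH, no polynomial-time TSP algorithm has domination ratio $1-n^{-\omega(\log n)}$, even for symmetric costs in $\{0,1\}$.*

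*(b) Under ETH, no polynomial-time QAP algorithm has domination ratio $1-n^{-\omega(1)}$.*

*(c) Fix $\varepsilon>0$. Unless P = NP, no polynomial-time algorithm finds, for every $f$ of the form (1) with $n$ large, a permutation $\sigma$ with $f(\sigma)-\mathbb Ef\ge n^{-2+\varepsilon}(\max f-\mathbb Ef)$.*

Thus, under ETH, **the best polynomial-time domination ratio for the TSP is $1-\exp(-\Theta(\log^2 n))$.**

**Notation.** Write $(n)_j=n(n-1)\cdots(n-j+1)$, so that $(n)_j\ge(n/e)^j$ for $j\le n$. We identify a permutation $\sigma$ with the set of pairs $(i,\sigma(i))$. For uniform $\sigma$ and any set $\rho$ of pairs,
$$\mathbb P(\rho\subseteq\sigma)\le(3/n)^{|\rho|}.\tag{2}$$

## 2. Proof of Theorem 1

It suffices to treat directed tours, since each undirected tour has two orientations. Let $c$ be the cost function on the arcs of the complete loopless digraph. Functions on arcs are extended to sets of arcs by summation. A *linear forest* is a union of vertex-disjoint directed paths. When we count its paths, isolated vertices count as paths.

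We first split the cost into a loss and a gain, with the gain supported on a sparse regular digraph. We then build one tour that has at least as much gain, and at most as much loss, as almost every tour.

Fix a rational $0<\gamma\le\min(\delta/4,1/20)$ and put
$$D=\lceil n^{1-\gamma}\rceil,\qquad M=\lceil n^{2-2\gamma}\rceil,\qquad z=n^{\gamma/2},\qquad h=\lceil 2(k+2)/\gamma\rceil .$$
Let $t$ be the power of two in $[n^{3\gamma},2n^{3\gamma})$. Uniformly in $k$,
$$h\log n=o(n/t),\quad n/t=o(M/n),\quad M/n=o(D),\quad zD=o(n),\quad t^3/D=O(n^{-1/2}).\tag{3}$$
We assume that $n$ exceeds a constant depending on $\delta$. Smaller instances are solved exactly.

### 2.1 Gains and losses

Compute a cheapest set $R$ of arcs in which all in-degrees and out-degrees equal $D$. This is a transportation problem with unit capacities. By complementary slackness, an optimal dual solution gives numbers $u_i,v_j$ such that $c_{ij}-u_i-v_j$ is nonpositive on $R$ and nonnegative outside $R$.

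Subtracting $u_i+v_j$ from $c_{ij}$ changes the cost of every tour by the same amount. So we may assume that
$$c=\ell-g,$$
where the *loss* $\ell\ge0$ vanishes on $R$ and the *gain* $g\ge0$ vanishes outside $R$.

Call the $M$ arcs of largest loss *expensive*, breaking ties arbitrarily, and call all other arcs *cheap*. Let $\theta$ be the smallest loss of an expensive arc. A vertex is *bad* if it meets more than $n/10$ expensive arcs, and *good* otherwise. There are at most $20M/n=o(D)$ bad vertices.

### 2.2 The largest gains

Choose $6h$ vertex-disjoint arcs of $R$ greedily, each time taking an available arc of largest gain. This is possible because $12h$ vertices meet at most $24hD<nD$ arcs of $R$. Let $\lambda$ be the gain of the last arc chosen.

Call an arc *heavy* if its gain exceeds $\lambda$. Every heavy arc lies in $R$ and meets a chosen arc, so there are at most $24hD$ heavy arcs. Put
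$$\hat g=\min(g,\lambda),\qquad S=\hat g(R)/D .$$

Next compute a linear forest $F_0\subseteq R$ of maximum gain among those with at most $2h$ arcs, and put $W=g(F_0)$.

Colour coding [AYZ] does this in time $2^{O(h)}$ times a polynomial. In that time one can construct a family of colourings with $4h$ colours such that every set of at most $4h$ vertices is coloured injectively by some member. For each colouring, use dynamic programming over the set of colours used, the last vertex and the number of arcs. A transition adds a vertex of a new colour, either along an arc of $R$ or as the start of a new path. This is the only step of the algorithm whose running time is not polynomial in the input length.

The arcs of $F_0$ cover at most $4h$ vertices, so at least $2h$ of the greedy arcs avoid them. Add $2h$ such arcs to $F_0$. We obtain a linear forest $F\subseteq R$, whose arcs cover a vertex set $V(F)$, with
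$$|F|\le4h,\qquad |V(F)|\le 8h,\qquad g(F)\ge W+2h\lambda.\tag{4}$$

**Lemma 4.** *With probability at least $1-n^{-k}$, a uniformly random tour $T$ satisfies*
$$g(T)\le W+h\lambda+S/32\qquad\text{and}\qquad \ell(T)\ge\theta M/(2n).$$

*Proof.* We first work with a uniform permutation $\sigma$, giving loops weight zero. Let $a$ be a function from arcs to $[0,1]$ with total sum $A$. For each arc $x$ we have $z^{a(x)}\le1+za(x)$. Expanding the product over $x\in\sigma$ and using (2) gives
$$\mathbb E z^{a(\sigma)}\le\prod_x\big(1+3za(x)/n\big)\le e^{3zA/n}\le z^{3zA/n}.$$
Hence
$$\mathbb P\big(a(\sigma)\ge h+3zA/n\big)\le z^{-h}\le n^{-k-2}.$$

Apply this to the indicator of the heavy arcs and, if $\lambda>0$, to $\hat g/\lambda$. Recall that $zD=o(n)$. Except with probability $2n^{-k-2}$, the permutation contains at most $2h$ heavy arcs and satisfies $\hat g(\sigma)\le h\lambda+S/32$. The latter is trivial if $\lambda=0$.

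Chatterjee [Ch, Proposition 1.1] proved that, for $a$ as above and $s\ge0$,
$$\mathbb P\big(|a(\sigma)-A/n|\ge s\big)\le2\exp\Big(-\frac{s^2}{4A/n+2s}\Big).$$
So, except with probability $2e^{-M/(20n)}\le n^{-k-2}$, the permutation contains at least $M/(2n)$ expensive arcs.

A uniform permutation is a tour with probability $1/n$. Thus a uniform tour has all three properties except with probability at most $3n^{-k-1}\le n^{-k}$.

The heavy arcs of such a tour form a linear forest in $R$ with at most $2h$ arcs, so their gain is at most $W$. On its other arcs $g=\hat g$. Each expensive arc has loss at least $\theta$. Both inequalities follow. ∎

### 2.3 A forest with few paths

The layering in the next proof is an idea from Alon's work on linear arboricity [Al].

**Lemma 5.** *In polynomial time one can find a linear forest $P\subseteq R$ with at most $4n/t+1$ paths and $\hat g(P)\ge S/2$.*

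*Proof.* Give the vertices 12-wise independent uniform labels $\varphi(x)\in\{1,\dots,t\}$. Polynomials over a field of characteristic two provide a sample space of size at most $(2n)^{12}$.

Call $\varphi$ *balanced* if, for every vertex and every label, the numbers of in-neighbours and of out-neighbours in $R$ with that label both lie in $(1\pm1/t)D/t$. Each such count has twelfth central moment $O((D/t)^6)$. So it leaves this range with probability $O((t^3/D)^6)=O(n^{-3})$. There are $2nt$ counts, so $\varphi$ is balanced with probability at least $1-1/n$.

Let $H$ consist of the arcs $(x,y)\in R$ with $\varphi(y)=\varphi(x)+1$. It is acyclic, and $\mathbb E\hat g(H)=\frac{t-1}{t^2}\hat g(R)$. By searching the sample space we find a balanced $\varphi$ with
$$\hat g(H)\ge\Big(\frac{t-1}{t^2}-\frac1n\Big)\hat g(R).$$

All in-degrees and out-degrees of $H$ are at most $d=(1+1/t)D/t$. Double counting shows that at most $2n/t$ vertices have label $t$. Hence
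$$\frac{|H|}{d}\ge n\Big(1-\frac2t\Big)\frac{1-1/t}{1+1/t}\ge n-\frac{4n}t,\qquad \frac{\hat g(H)}d\ge\frac S2 .$$

Consider the nonnegative vectors on $H$ whose in-sums and out-sums are at most $1$ and whose total is at least $\lfloor n-4n/t\rfloor$. They form a network flow polytope, which has integral vertices. It contains the constant vector $1/d$. Let $P$ be a vertex of this polytope maximizing $\hat g$.

Since $H$ is acyclic, $P$ is a linear forest. It has $n-|P|\le 4n/t+1$ paths, and $\hat g(P)\ge S/2$. ∎

### 2.4 Completing the tour

Delete from $P$ the at most $16h$ arcs that meet $V(F)$, and add $F$. The result is a linear forest in $R$ with $p\le5n/t$ paths.

We turn it into a tour by local moves, in the spirit of Karp's patching [Ka]. No move deletes an arc of $F$. Let $U$ denote the $\hat g$-weight of the current arcs outside $F$. Initially
$$U\ge\max(0,\ S/2-16h\lambda).\tag{5}$$

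**Phase 1: make all path ends good.** Suppose that a path ends at a bad vertex $a$. Consider the out-neighbours $y$ of $a$ in $R$ such that $y\notin V(F)$, and $y$ and its neighbours in the current forest are all good. There are at least $D-8h-60M/n\ge D/2$ of them.

Each arc meets two vertices, so for one such $y$ the current arcs at $y$ have total $\hat g$-weight at most $4U/D$. Delete these arcs and add $(a,y)$.

We still have a linear forest in $R$. It has at most one more path, $a$ is no longer a last vertex, and all new ends are good. Treat bad first vertices symmetrically. After at most $2p$ moves there are at most $3p$ paths, and all their ends are good.

**Phase 2: merge the paths.** While there are at least two paths, take a shortest one, say from $b$ to $a$, where possibly $a=b$. The other paths contain at least $n/2-3p$ arcs. Since $a$ and $b$ are good, at least
$$n/2-3p-4h-n/5\ge n/4$$
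of these arcs $(x,y)$ lie outside $F$ and have both $(x,b)$ and $(a,y)$ cheap.

One such arc has $\hat g$-weight at most $4U/n$. Replace it by $(x,b)$ and $(a,y)$. This merges two paths and creates no new end. Fewer than $3p$ moves produce a Hamilton path $x_1\dots x_n$ with good ends.

**Phase 3: close the path.** For $1\le i<j\le n-1$ consider the tour
$$x_1\dots x_i\ \ x_{j+1}\dots x_n\ \ x_{i+1}\dots x_j\ \ x_1 .$$
It drops $(x_i,x_{i+1})$ and $(x_j,x_{j+1})$. It adds $(x_i,x_{j+1})$, $(x_n,x_{i+1})$ and $(x_j,x_1)$.

At most $4hn+M+n^2/5$ pairs $(i,j)$ drop an arc of $F$ or add an expensive arc. So at least $n^2/4$ pairs do neither. Each arc is dropped by at most $n$ pairs, so one of these pairs drops $\hat g$-weight at most $4U/n$. Output its tour $T^*$.

**Comparison with a random tour.** The tour $T^*$ has at most $6p+3$ arcs outside $R$, and all of them are cheap. By (3),
$$\ell(T^*)\le(6p+3)\theta\le\theta M/(2n).$$

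There were at most $5p=o(D)$ moves, and each preserved at least a fraction $1-4/D$ of $U$. So the final value of $U$ is at least half its initial value. By (4) and (5),
$$
\begin{aligned}
g(T^*)&\ge W+2h\lambda+\tfrac12\max(0,\ S/2-16h\lambda)\\
&\ge W+2h\lambda+\tfrac1{16}(S/2-16h\lambda)=W+h\lambda+S/32 .
\end{aligned}
$$
By Lemma 4, $c(T^*)\le c(T)$ for all but a fraction $n^{-k}$ of the tours $T$. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

A $k$-wise uniform distribution reproduces the first $\lfloor k/2\rfloor$ moments of $f$. These moments alone say little about quantiles, because the coefficients of $f$ may have widely different sizes. We will show that, after conditioning on boundedly many values of $\sigma$, the function agrees on a suitable event with one whose $L^q$ norms are $O(q^2)$. This growth rate suffices for a one-sided moment argument.

### 3.1 Conventions and tools

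A *cell* is an element of the board $[n]^2$. Two cells are *compatible* if they lie in different rows and different columns. A *partial permutation* is a set of pairwise compatible cells. A *kernel* is a function on ordered pairs of compatible cells. For a function $u$ on cells and a kernel $w$, write
$$[u](\sigma)=\sum_{a\in\sigma}u(a),\qquad [w](\sigma)=\sum_{a,b\in\sigma,\ a\ne b}w(a,b).$$
Functions $[u]$ are called *linear*; they include the constants. Functions $[u]+[w]$ are called *quadratic*; they are exactly the functions (1).

Conditioning on $\rho\subseteq\sigma$, for a partial permutation $\rho$, removes the rows and columns of $\rho$ from the board. Linear functions stay linear, and $[w]$ becomes the sum of a linear function and the function given by the restricted kernel. A $k$-wise uniform distribution becomes $(k-|\rho|)$-wise uniform.

The proof is by contradiction, so we work with sequences of instances in which $n\to\infty$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on the sequence. They do not depend on its term or on the moment order $q$. Probabilities and norms refer to uniform $\sigma$ unless stated otherwise.

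We use three published inequalities.

* **Bonami's inequality** [Bo]. A polynomial $P$ of degree at most $2$ in independent uniform signs has $\|P\|_q\le(q-1)\|P\|_2$ for $q\ge2$. With the Paley–Zygmund inequality, this gives $\mathbb P(|P|\ge\|P\|_2/2)\ge1/144$.

* **The polynomial Littlewood–Offord inequality** ([RV]; see [MNV, Theorem 1.3]). Suppose that a multilinear polynomial of degree $d$ in independent uniform signs has $r$ variable-disjoint monomials of degree $d$, each with coefficient at least $1$ in absolute value. Then it lies in a given open interval of length $1$ with probability $O(r^{-1/(d2^{d+1})})$.

* **Chatterjee's moment inequality** [Ch, Proposition 1.2]. For even $q$, we have $\|[u]-\mathbb E[u]\|_q^2\le(q-1)\|\Gamma\|_{q/2}$, where
$$\Gamma=\frac1{4n}\sum_{i,j}\big(u(i,\sigma i)+u(j,\sigma j)-u(i,\sigma j)-u(j,\sigma i)\big)^2.$$

### 3.2 Moments of tame functions

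Call $u$ *tame* if $|u|\le1$ and $\sum_a u(a)^2=O(n)$. Call a kernel $w$ *tame* if
$$|w|\le1,\qquad\sum_{a,b}w(a,b)^2=O(n^2),\qquad\max_a\sum_b\big(w(a,b)^2+w(b,a)^2\big)=O(n).$$

**Lemma 6.** *Let $u$ and $w$ be tame. Then, for $q\ge1$:*

1. *$\|[u^2]+[w^2]\|_q=O(q^2)$;*
2. *$\|[u]-\mathbb E[u]\|_q=O(q^2)$;*
3. *there is a linear function $L$, independent of $q$, with $\|[w]-L\|_q=O(q^2)$.*

*Proof.* It suffices to treat even integers $q$.

(1) Write $[u^2]+[w^2]=\sum_{A\subseteq\sigma}y(A)$, where $|A|\in\{1,2\}$ and $0\le y\le2$. By (2), its $q$-th moment is at most
$$\sum_{A_1,\dots,A_q}y(A_1)\cdots y(A_q)\,(3/n)^{|A_1\cup\dots\cup A_q|}.$$
For any set $K$ of at most $2q$ cells,
$$\sum_Ay(A)(3/n)^{|A\setminus K|}=O(q^2).$$
Indeed, the sets inside $K$ contribute $O(q^2)$, the pairs with exactly one cell in $K$ contribute $O(q)$, and the sets disjoint from $K$ contribute $O(1)$. Now sum over $A_q,\dots,A_1$ in turn.

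(2) We have $\Gamma\le2[u^2]+\frac2n\sum_au(a)^2$. Apply Chatterjee's inequality and part (1).

(3) For a transposition $\tau$, put $\partial_\tau F(\sigma)=F(\sigma)-F(\sigma\tau)$. For a set $\mathcal M$ of $m=\lfloor n/2\rfloor$ disjoint transpositions, put
$$H_{\mathcal M}=\frac14\sum_{\{\tau,\tau'\}\subseteq\mathcal M,\ \tau\neq\tau'}\partial_\tau\partial_{\tau'}[w].$$
For $\xi\in\{\pm1\}^{\mathcal M}$, let $\sigma^\xi=\sigma\prod_{\xi_\tau=-1}\tau$. Then $[w](\sigma^\xi)$ is a multilinear polynomial of degree at most $2$ in $\xi$, and $H_{\mathcal M}(\sigma^\xi)$ is its homogeneous part of degree $2$.

Only eight summands of $[w](\sigma^\xi)$ contribute to the coefficient of $\xi_\tau\xi_{\tau'}$: those with one row moved by $\tau$ and the other by $\tau'$. So Cauchy–Schwarz gives
$$\mathbb E_\xi H_{\mathcal M}(\sigma^\xi)^2\le8\,\mathbb E_\xi[w^2](\sigma^\xi).$$
For each fixed $\xi$, the permutation $\sigma^\xi$ is uniform. Bonami's and Jensen's inequalities therefore give
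$$\|H_{\mathcal M}\|_q\le\sqrt8\,q\,\|[w^2]\|_{q/2}^{1/2}=O(q^2).$$
The average $H$ of $H_{\mathcal M}$ over all $\mathcal M$ obeys the same bound.

As in [BS, §7], quadratic functions lie in the sum of four isotypic components of $L^2(S_n)$. Their characters are
$$1,\qquad c_1-1,\qquad \chi_1=\tfrac12(c_1^2-3c_1)+c_2,\qquad\chi_2=\tfrac12(c_1^2-3c_1)-c_2+1,$$
where $c_j$ counts cycles of length $j$. The first two components consist of linear functions. Write accordingly $[w]=L+F_1+F_2$. The degrees of $\chi_1$ and $\chi_2$ are $d_1=(n^2-3n)/2$ and $d_2=d_1+1$.

The map $[w]\mapsto H$ is convolution with a class function. On the component with character $\chi$ it is multiplication by
$$\frac14\binom m2\frac{\chi(\mathrm{id})-2\chi(\tau)+\chi(\tau\tau')}{\chi(\mathrm{id})}.$$
For the four characters, the numerator of the last fraction equals $0,0,4,4$ respectively. Hence
$$H=\binom m2\Big(\frac{F_1}{d_1}+\frac{F_2}{d_2}\Big),\qquad\text{so}\qquad[w]-L=\frac{d_1}{\binom m2}H+\frac{F_2}{d_2}.$$

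By orthogonality, $\|F_2\|_2=O(\|H\|_2)=O(1)$. The projection formula
$$F_2(\sigma)=d_2\,\mathbb E_\pi\,\chi_2(\pi)F_2(\sigma\pi)$$
and $\|\chi_2\|_2=1$ give $\|F_2/d_2\|_\infty\le\|F_2\|_2=O(1)$. Since $d_1/\binom m2=O(1)$, part (3) follows. ∎

### 3.3 An inverse Littlewood–Offord lemma

A *switch* is an ordered pair $\alpha=(a,c)$ of compatible cells. It spans a $2\times2$ submatrix. Give its corners $a,c$ the sign $+$, and the other two corners the sign $-$. Two switches are *disjoint* if they share no row and no column.

For a linear function $[u]$, let $\Delta(\alpha)$ be the signed sum of $u$ over the corners of $\alpha$.

For a quadratic function $[u]+[w]$, take $w$ symmetric. For disjoint switches $\alpha,\beta$, let
$$\Delta(\alpha,\beta)=\sum_{x,y}\operatorname{sign}(x)\operatorname{sign}(y)\,w(x,y),$$
where $x$ runs over the corners of $\alpha$ and $y$ over the corners of $\beta$. For other pairs put $\Delta(\alpha,\beta)=0$.

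**Lemma 7.** *Suppose that $\mathbb P(|F|\le1)=\Omega(1)$.*

*(a) If $F$ is linear, then $\sum_\alpha\min(1,\Delta(\alpha)^2)=O(n^3)$.*

*(b) If $F$ is quadratic, then there is a set $\mathcal S$ of $O(n^3)$ switches such that*
$$\sum_{\alpha,\beta\notin\mathcal S}\min(1,\Delta(\alpha,\beta)^2)=O(n^6).$$

*Proof.* We prove (b) first. Consider the symmetric functions $\psi$ on pairs of switches such that
$$0\le\psi\le\min(1,\Delta^2),\qquad\sum_\beta\psi(\alpha,\beta)\le n^3\quad\text{for all }\alpha.$$
Choose one whose total sum is largest, and write this sum as $Vn^6$. Let $\mathcal S$ be the set of $\alpha$ for which $\sum_\beta\psi(\alpha,\beta)=n^3$. Then $|\mathcal S|\le Vn^3$. By maximality, $\psi=\min(1,\Delta^2)$ on pairs with both switches outside $\mathcal S$. So it suffices to prove $V=O(1)$.

Suppose that $V\to\infty$ along a subsequence. Order the rows at random, independently of $\sigma$, and list the cells of $\sigma$ in this order. Pair consecutive cells into switches $\alpha_1,\alpha_2,\dots$. Any $j$ of these are uniformly distributed over the $(n)_{2j}^2$ sequences of $j$ disjoint switches.

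Fix an integer $r$. Take disjoint sets of indices $I_1,I_1',\dots,I_r,I_r'$, each of size $l=\lfloor n/(4r)\rfloor$, and put
$$Z_j=\sum_{s\in I_j,\ s'\in I'_j}\psi(\alpha_s,\alpha_{s'}).$$
Its mean is $\mu=l^2Vn^6/(n)_4^2$, which tends to infinity. Split the terms of $Z_j^2$ according to whether the two factors share two, one or no indices. This gives
$$\mathbb EZ_j^2\le\mu+\frac{2l^3n^3\cdot Vn^6}{(n)_6^2}+\frac{l^4(Vn^6)^2}{(n)_8^2}=O(\mu)+(1+o(1))\mu^2 .$$
By Chebyshev's inequality, all the $Z_j$ exceed $16$ with probability $1-o(1)$.

Now take independent uniform signs $\xi_s$, one for each index, and $y_I$, one for each of the $2r$ index sets. For $s\in I$, replace the two cells of $\alpha_s$ by its other two corners if $\xi_sy_I=-1$. The resulting permutation is again uniform.

Given everything except $y$, its $F$-value is a multilinear polynomial of degree at most $2$ in $y$. The coefficient of $y_{I_j}y_{I'_j}$ is
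$$\frac12\sum_{s\in I_j,\ s'\in I'_j}\xi_s\xi_{s'}\Delta(\alpha_s,\alpha_{s'}).$$
As functions of $\xi$, these $r$ coefficients are independent, and the $j$-th has second moment at least $Z_j/4$. If all $Z_j\ge16$, each coefficient has absolute value at least $1$ with probability at least $1/144$. So, except with probability $O(1/r)$, at least $r/200$ of them do.

The Littlewood–Offord inequality now bounds $\limsup\mathbb P(|F|\le1)$, along the subsequence, by a quantity that tends to $0$ as $r\to\infty$. This is a contradiction.

For (a), put $\psi=\min(1,\Delta^2)$, write its total as $Vn^3$, and suppose $V\to\infty$. Then $Z_j=\sum_{s\in I_j}\psi(\alpha_s)$ has mean $\mu=lVn^3/(n)_2^2\to\infty$ and second moment at most $\mu+(1+o(1))\mu^2$. The polynomial in $y$ now has degree at most $1$, and the coefficient of $y_{I_j}$ is $\frac12\sum_{s\in I_j}\xi_s\Delta(\alpha_s)$. The rest of the argument is unchanged. ∎

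### 3.4 Conditioning on exceptional cells

A family $\mathcal B$ of single cells and compatible pairs is *sparse* if it has $O(n)$ single cells and $O(n^2)$ pairs, and each cell lies in $O(n)$ of the pairs. By Lemma 6(1), the number $N$ of its members contained in $\sigma$ satisfies $\|N\|_q=O(q^2)$.

**Lemma 8.** *Let $\mathcal B$ be sparse, let $E$ be an event of probability $\Omega(1)$, and let $\Phi\ge1$ be a function with $\|\Phi\|_2=O(1)$. Then there is a partial permutation $\rho$ of size $O(1)$ such that*
$$\mathbb P\big(E\text{ holds and }\sigma\setminus\rho\text{ contains no member of }\mathcal B\ \big|\ \rho\subseteq\sigma\big)=\Omega(1)$$
*and $\mathbb E[\Phi\mid\rho\subseteq\sigma]=O(1)$.*

*Proof.* Denote these two quantities by $x(\rho)$ and $y(\rho)$. Choose a constant $m$ with $\mathbb P(N>m)\le\mathbb P(E)/2$. Let $\rho$ range over the partial permutations that are unions of at most $m$ members of $\mathcal B$, including the empty union.

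For $\sigma\in E$ with $N\le m$, take $\rho$ to be the union of all members contained in $\sigma$. This shows that
$$\sum_\rho\mathbb P(\rho\subseteq\sigma)\,x(\rho)\ge\mathbb P(E)/2.$$
On the other hand, by Cauchy–Schwarz,
$$\sum_\rho\mathbb P(\rho\subseteq\sigma)\,y(\rho)\le\mathbb E\big[(1+N)^m\Phi\big]=O(1).$$
So some $\rho$ has $x(\rho)/y(\rho)=\Omega(1)$. Since $x\le1\le y$, both claims follow. ∎

### 3.5 A one-sided moment lemma

The next lemma is a variant of Hardy's classical criterion for the Stieltjes moment problem.

**Lemma 9.** *Let $(X,Y)$ and $(X',Y')$ be random vectors in $\mathbb R\times[0,\infty)$ with the same mixed moments of all orders. Suppose that $\mathbb E\big(e^{\eta\sqrt{|X|}}+e^{\eta\sqrt Y}\big)<\infty$ for some $\eta>0$. If $\mathbb P(Y'=0,\,X'>0)=0$, then $\mathbb P(Y=0,\,X>0)=0$.*

*Proof.* For some constant $C$ and all $j\ge1$,
$$\mathbb E|X'|^{j/2}\le(\mathbb EX^{2j})^{1/4}\le(Cj)^j,$$
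and similarly for $Y'$. After decreasing $\eta$, the integrability hypothesis therefore holds for $(X',Y')$ too.

For each $j\ge0$, the function $\zeta\mapsto\mathbb E[X^j\cos(\zeta\sqrt Y)]$ is analytic in the strip $|\operatorname{Im}\zeta|<\eta/2$. Its Taylor series at $0$ is determined by the mixed moments. So it equals the corresponding function for $(X',Y')$. Averaging over $\zeta\in[0,T]$ and letting $T\to\infty$ gives
$$\mathbb E[X^j;\,Y=0]=\mathbb E[X'^j;\,Y'=0].$$

Thus the measures $\nu=\mathbb P(X\in\cdot\,,Y=0)$ and $\nu'=\mathbb P(X'\in\cdot\,,Y'=0)$ have the same moments. Also $\nu'$ is supported on $(-\infty,0]$. Integrating $\sum_j\zeta^{2j}x^j/(2j)!$ against both measures gives, for $|\zeta|<\eta$,
$$\int_{x>0}\cosh(\zeta\sqrt x)\,d\nu=\int_{x\le0}\cos(\zeta\sqrt{-x})\,d(\nu'-\nu).$$

The right side is analytic in the strip $|\operatorname{Im}\zeta|<\eta$ and is bounded by $2$ on the real axis. The left side is a power series in $\zeta$ with nonnegative coefficients. By Pringsheim's theorem, a finite radius of convergence would force a singularity on the positive real axis, and the right side has none.

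So the series converges everywhere, and by monotone convergence the left integral is at most $2$ for all real $\zeta$. Letting $\zeta\to\infty$ gives $\nu((0,\infty))=0$. ∎

### 3.6 Proof of the inequality in Theorem 2

Suppose that it fails for some $\varepsilon$. Subtracting a constant from each objective, we obtain a sequence of quadratic functions $f$ and $k$-wise uniform distributions $\mathcal D$, with $k\to\infty$, such that
$$f\le0\text{ on }\operatorname{supp}\mathcal D,\qquad\mathbb P(f>0)\ge\varepsilon .$$
Here $n>k$, since otherwise $\mathcal D$ is uniform.

We will multiply $f$ by positive numbers, and condition both distributions three times on $O(1)$ cells. Throughout, $f\le0$ on $\operatorname{supp}\mathcal D$, and $\mathcal D$ remains $(k-O(1))$-wise uniform.

**Step 1: the quadratic part.** Divide $f$ by a median of its distribution on the event $\{f>0\}$. Then
$$\mathbb P(|f|\le1)\ge\varepsilon/2,\qquad\mathbb P(f\ge1)\ge\varepsilon/2.$$
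Write $f=[u]+[w]$ with $w$ symmetric, and take $\mathcal S$ from Lemma 7(b).

Pick a uniformly random ordered pair of compatible cells $c,c'$. On the board with their rows and columns removed, define
$$v(a,b)=\Delta\big((a,c),(b,c')\big),\qquad B=\{a:\ (a,c)\in\mathcal S\text{ or }(a,c')\in\mathcal S\}.$$
The expectation of $|B|$ is $O(n)$, and that of $\sum_{a,b\notin B}\min(1,v(a,b)^2)$ is $O(n^2)$. Also, for at least a fraction $\varepsilon/4$ of the pairs $c,c'$, we have $\mathbb P(f\ge1\mid c,c'\in\sigma)\ge\varepsilon/4$. By Markov's inequality we can fix one of these pairs for which
$$|B|=O(n),\qquad\sum_{a,b\notin B}\min(1,v(a,b)^2)=O(n^2).$$
Condition on $c,c'\in\sigma$.

We claim that $f-[v]$ is now linear. One of the sixteen terms $\pm w(x,y)$ of $v(a,b)$ is $w(a,b)$. In each other term $x\ne a$ or $y\ne b$; say $x\ne a$. Then $x$ is determined by the row of $a$ alone, or by the column of $a$ alone, while $y$ is determined by $b$. As $a$ runs over $\sigma\setminus\{b\}$, it visits every remaining row and column, other than those of $b$, exactly once. So the sum of this term over $a$ is a function of $b$ alone. This proves the claim.

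Add to $B$, all at once, the $O(n)$ cells $a\notin B$ for which
$$\sum_{b\notin B}\Big(\min(1,v(a,b)^2)+\min(1,v(b,a)^2)\Big)>n.$$
Put $w_0(a,b)=v(a,b)$ if $a,b\notin B$ and $|v(a,b)|\le1$, and $w_0(a,b)=0$ otherwise. Let $\mathcal B_1$ consist of the cells in $B$ and the pairs of cells outside $B$ on which $|v|>1$ in at least one order. Then $w_0$ is tame and $\mathcal B_1$ is sparse.

Apply Lemma 8 to $\mathcal B_1$, with $E=\{f\ge1\}$ and $\Phi=1$, and condition on the resulting partial permutation. Restrict $v$, $w_0$ and $\mathcal B_1$ to the new board. Let $N_1$ count the members of $\mathcal B_1$ contained in a permutation of this board.

The function $f-[v]$ is still linear, and $[v]=[w_0]$ when $N_1=0$. By Lemma 6(3), there are a linear $L$ and a quadratic $Q$ such that
$$f=L+Q\ \text{ on }\{N_1=0\},\qquad\|Q\|_q=O(q^2),\qquad\mathbb P(f\ge1,\ N_1=0)=\Omega(1).\tag{6}$$

**Step 2: the linear part.** Divide $f$, $L$ and $Q$ by a median of $f$ on the event $\{f\ge1,\,N_1=0\}$. This median is at least $1$, so (6) still holds. In addition, we now have $\mathbb P(|f|\le1,\,N_1=0)=\Omega(1)$. Since $\|Q\|_2=O(1)$, it follows that $\mathbb P(|L|\le C)=\Omega(1)$ for some constant $C\ge1$.

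Write $L=[u]$ and apply Lemma 7(a) to $L/C$. By averaging over the second cell of the switch, we find a cell $(i_0,j_0)$ such that
$$u'(i,j)=u(i,j)-u(i,j_0)-u(i_0,j)+u(i_0,j_0)$$
satisfies $\sum_a\min(1,u'(a)^2)=O(n)$. The function $L-[u']$ is constant.

Let $\mathcal B_2$ be the sparse family of cells with $|u'|>1$, and let $N_2$ count its cells in $\sigma$. Let $u_0$ equal $u'$ outside $\mathcal B_2$ and $0$ on it. Then $u_0$ is tame. By Lemma 6(2), the function
$$G=Q+[u_0]-\mathbb E[u_0]$$
has $\|G\|_q=O(q^2)$. Expanding the exponentials shows that, for a small constant $\eta>0$,
$$\Phi=e^{\eta\sqrt{|G|}}+e^{\eta\sqrt{N_1+N_2}}$$
has $\|\Phi\|_2=O(1)$.

Apply Lemma 8 to $\mathcal B_2$, with this $\Phi$ and $E=\{f\ge1,\,N_1=0\}$. Condition on the resulting $\rho$. Let $N$ be $N_1$ plus the number of cells of $\mathcal B_2$ in $\sigma\setminus\rho$. Here $G$ and $N_1$ are evaluated on all of $\sigma$, including $\rho$. Both $G$ and $N$ are quadratic.

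On $\{N=0\}$ the function $[u']-[u_0]$ is constant. So on this event $f=G-\kappa$, for some number $\kappa$. For the conditioned distributions we therefore have
$$\mathbb E\big(e^{\eta\sqrt{|G|}}+e^{\eta\sqrt N}\big)=O(1),\tag{7}$$
$$\mathbb P(N=0,\ G\ge\kappa+1)=\Omega(1),\qquad\mathbb P_{\mathcal D}(N=0,\ G>\kappa)=0.\tag{8}$$

By (7) and (8), $\kappa$ is bounded above. By (7), replacing $\kappa$ with $\max(\kappa,-C')$ for a large constant $C'$ preserves (8). So we may assume that $\kappa$ is bounded. Replacing $G$ by $G-\kappa$, we may then assume $\kappa=0$.

**Step 3: the limit.** The function $G^iN^j$ is a linear combination of indicators of events $\rho\subseteq\sigma$ with $|\rho|\le2(i+j)$. So, for fixed $i$ and $j$, it eventually has the same mean under both distributions. By (7), these means are bounded.

Pass to a subsequence along which the two laws of $(G,N)$ converge weakly. Let $(X,Y)$ be the limit under the uniform distribution and $(X',Y')$ the limit under $\mathcal D$. Boundedness of the higher moments implies that all mixed moments converge. So the two limits have the same mixed moments. By (7) and Fatou's lemma, they satisfy the integrability hypothesis of Lemma 9.

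Since $N$ takes nonnegative integer values, (8) and the portmanteau theorem give
$$\mathbb P(Y=0,\ X\ge1)>0,\qquad\mathbb P(Y'<1,\ X'>0)=0.$$
This contradicts Lemma 9. ∎

### 3.7 The algorithm

It remains to construct the support of a $k$-wise uniform distribution in time $n^{O(k)}$. We use the support reduction method of Koller and Megiddo [KM].

Suppose that we have a $k$-wise uniform distribution on $S_{j-1}\subset S_j$. Multiply on the right by the transposition $(i\ j)$, where $i\in[j]$ is uniform and independent, and $(j\ j)$ is the identity. This operation sends the uniform distribution on $S_{j-1}$ to the uniform distribution on $S_j$. For fixed $i$, any $k$ values of the product depend on at most $k$ values of the first factor. So the result is $k$-wise uniform on $S_j$, and its support has grown by a factor of at most $j$.

Being $k$-wise uniform is a system of at most $(n^2+1)^k$ linear equations in the probabilities, namely $\mathbb P(\rho\subseteq\sigma)=1/(j)_{|\rho|}$ for partial permutations $\rho$ with $|\rho|\le k$. Compute a basic nonnegative solution on the current support. It has at most $(n^2+1)^k$ nonzero entries.

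Do this for $j=2,\dots,n$, and output the best permutation in the final support. This completes the proof of Theorem 2. ∎

## 4. Proof of Theorem 3

**(a)** We use padding, as in [GKY, KOP]. ETH implies that, for some $\eta_0>0$, Hamiltonian Path on $m$ vertices cannot be solved in time $O(2^{\eta_0m})$ [IPZ].

Given a graph on $m$ vertices, fix a small $\eta>0$ and add isolated vertices until there are $n=\lceil2^{\eta m}\rceil>m$. Give edges cost $0$ and non-edges cost $1$. A tour costs at most $n-m+1$ exactly when it contains a Hamilton path of the original graph.

If such a path exists, then at least a fraction $(n-m)!/(n-1)!>n^{-m}$ of the tours contain it. For large $m$, an algorithm with ratio $1-n^{-\omega(\log n)}$ must therefore output a tour of cost at most $n-m+1$. A polynomial running time in $n$ is $2^{O(\eta m)}$, which is a contradiction for small $\eta$.

**(b)** Given a graph on $[n]$, let $f(\sigma)$ count its edges inside $\sigma(\{1,\dots,k\})$. If the graph has a $k$-clique, then at least a fraction $n^{-k}$ of the permutations attain the value $\binom k2$.

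An algorithm with ratio $1-n^{-\omega(1)}$ would therefore solve $k$-Clique, for every fixed $k$, in polynomial time with exponent independent of $k$. This contradicts ETH; see [CFK, Chapter 14].

**(c)** We may assume $\varepsilon<1$. Put $\beta=\varepsilon/4$. By Zuckerman's theorem [Zu], it is NP-hard to distinguish $n$-vertex graphs with clique number at most $n^\beta$ from those with clique number at least $n^{1-\beta}$.

Let $q=\lceil n^\beta\rceil$. Let $A$ be the set of fixed points of $\sigma$, and let $e(A)$ be the number of edges inside $A$. The function
$$f(\sigma)=2e(A)-(1-1/q)|A|^2$$
has the form (1), and $|\mathbb Ef|\le\mathbb E|A|^2=2$.

In the first case, Turán's theorem gives $f\le0$, so $\max f-\mathbb Ef\le2$.

In the second case, take $A$ to be a clique of size $s=\lceil n^{1-\beta}\rceil\le n-2$. This gives
$$\max f-\mathbb Ef\ge s^2/q-s-2=\Omega(n^{2-3\beta}).$$
The assumed algorithm then finds $\sigma$ with $f(\sigma)-\mathbb Ef=\Omega(n^\beta)$, and so distinguishes the two cases. ∎

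## 5. What remains open

For the QAP, the exponent of the running time in Theorem 2 depends on $\varepsilon$, and the compactness argument gives no explicit bound on it. I do not know whether a single deterministic polynomial-time algorithm achieves ratio $1-o(1)$. Theorem 3(b) shows that, under ETH, ratio $1-1/\mathrm{poly}(n)$ would be best possible.
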